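\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Ph}{\vec\Phi}
\newcommand{\Ps}{\vec\Psi}
\newcommand{\ze}{\vec\zeta}
\newcommand{\vH}{\vec H}
\newcommand{\vW}{\vec W}
\newcommand{\II}{\mathbb I}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}

\title{Energy quantization for constrained Willmore surfaces\\ with arbitrary conformal structures}
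\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove energy quantization for closed constrained Willmore surfaces of fixed genus and bounded Willmore energy, with no assumption on the conformal structures. The only condition on the Lagrange multipliers is a lower bound for the surface tension, and we show by an example that it cannot be dropped. In particular, closed Willmore surfaces of fixed genus and bounded energy never lose energy in necks or collars, in any codimension.
\end{abstract}

\section{Introduction}

Let $\Ph:\Sigma\to\R^n$, $n\ge3$, be a smooth immersion of a closed, connected, oriented surface of genus $p$. We write $g$ and $\mu$ for the induced metric and measure, $\II$ for the second fundamental form, $\vH=\frac12\operatorname{tr}_g\II$ for the mean curvature and $K$ for the Gaussian curvature. The \emph{area}, the \emph{Willmore energy} and the \emph{Dirichlet energy} of the Gauss map are
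\[
\A(\Ph)=\mu(\Sigma),\qquad \W(\Ph)=\int_\Sigma|\vH|^2\dd\mu,\qquad \E(\Ph)=\int_\Sigma|\II|^2\dd\mu=4\W(\Ph)-8\pi(1-p).
\]
For $n=3$, let $\vec n$ be the unit normal and $\vH=H\vec n$. Then we also have the \emph{volume} $\mathcal V=-\frac13\int\langle\vec n,\Ph\rangle\dd\mu$ and the \emph{total mean curvature} $\mathcal M=\int H\dd\mu$. Following Scharrer and West \cite{SW}, we call $\Ph$ a \emph{constrained Willmore immersion} with coefficients $\alpha,\beta,\gamma\in\R$ if it is critical for $\W+\alpha\A+\beta\mathcal V+\gamma\mathcal M$, that is,
\begin{equation}\label{EL3}
\Delta_gH+2H(H^2-K)=2\alpha H+\beta+\gamma K.
\end{equation}
For $n>3$ we use the same name for critical points of $\W+\alpha\A$, and we set $\beta=\gamma=0$.

Equation \eqref{EL3} describes the equilibria of lipid membranes in the model of Helfrich \cite{He}. Indeed, the functional above equals
\[
\int_\Sigma\Big(H-\frac{c_0}2\Big)^2\dd\mu+\sigma\A+\beta\mathcal V,\qquad c_0=-\gamma,\quad\sigma=\alpha-\frac{\gamma^2}4,
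\]
where $c_0$ is the spontaneous curvature, $\sigma$ the \emph{surface tension} and $\beta$ the pressure.

A sequence of solutions with bounded energy may split into several limit surfaces, called \emph{bubbles}, which are joined by annular \emph{neck regions}. Energy quantization means that the necks carry no energy in the limit. For Willmore surfaces ($\alpha=\beta=\gamma=0$) this was proved by Bernard and Rivi\`ere \cite{BR}, provided that the conformal classes stay in a compact subset of the moduli space. Li and Yin \cite{LY1} gave a second proof. For degenerating conformal classes, Laurain and Rivi\`ere \cite{LR} identified a residue which governs the possible loss, and proved quantization if it decays fast enough. Martino \cite{Ma} obtained quantization in $\R^3$ under a bound on the Morse index. Li, Yin and Zhou \cite{LYZ} computed the loss in a neck as a multiple of the squared rotational residue times the conformal length, see also \cite{LQ}. They also constructed Willmore cylinders on which this residue does not vanish. To our knowledge, it has remained open whether closed surfaces can lose energy in this way.

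For constrained Willmore surfaces in $\R^3$, Scharrer and West \cite[Theorem 1.2]{SW} proved quantization under two assumptions: the conformal classes stay in a compact set, and $\W$, $\A$, $|\alpha|$, $|\beta|$, $|\gamma|$ are bounded. Our main theorem removes the first assumption and reduces the bounds on the coefficients to a one-sided condition.

\begin{thm}[Energy quantization]\label{thm:main}
Let $\Ph_k:\Sigma\to\R^n$ be constrained Willmore immersions with coefficients $\alpha_k,\beta_k,\gamma_k$. Suppose that for some $\Lambda\ge1$ and all $k$,
\begin{equation}\label{hyp}
\W(\Ph_k)\le\Lambda\qquad\text{and}\qquad \alpha_k\ge\frac{\gamma_k^2}{\Lambda}-\frac{\Lambda}{\A(\Ph_k)}.
\end{equation}
Then, along a subsequence, there are closed Riemann surfaces $\Sigma_1,\dots,\Sigma_Q$ of total genus at most $p$, finite sets $P_j\subset\Sigma_j$ and conformal constrained Willmore immersions $\ze_j:\Sigma_j\setminus P_j\to\R^n$, with a branch point or an end at each point of $P_j$, such that
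\begin{equation}\label{identity}
\lim_{k\to\infty}\W(\Ph_k)=\sum_{j=1}^Q\W(\ze_j)\qquad\text{and}\qquad\lim_{k\to\infty}\E(\Ph_k)=\sum_{j=1}^Q\E(\ze_j).
\end{equation}
\end{thm}

Here a puncture is a \emph{branch point} (an \emph{end}) if near it the surface is an $m$-sheeted graph, $m\ge1$, over a punctured disk (the exterior of a disk), with gradient tending to zero at the puncture. Condition \eqref{hyp} is scale invariant and follows from the bounds assumed in \cite{SW}. It holds for some $\Lambda$ whenever $\W$ is bounded and $\sigma\A$ is bounded from below, however large the tension, the pressure and the spontaneous curvature may be.

The next theorem describes how the $\ze_j$ arise. It also shows that the Gauss maps form no necks.

\begin{thm}\label{thm:cont}
In Theorem \ref{thm:main}, normalize $\A(\Ph_k)=1$ and $0\in\Ph_k(\Sigma)$. There are constants $\delta,L_0,C>0$, a finite rooted tree and, for each vertex $v$, points $x_k^v\in\R^n$ and radii $r_k^v\in(0,1]$, equal to $0$ and $1$ at the root, with the following properties.
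\begin{enumerate}[label=\arabic*)]
\item If $w$ is a child of $v$, then $r_k^w/r_k^v\to0$ and $(x_k^w-x_k^v)/r_k^v$ converges to a point $a^w$. The points belonging to the children of $v$ are distinct. We denote their set by $S^v$.
\item The immersions $(\Ph_k-x_k^v)/r_k^v$ converge smoothly in $\R^n\setminus S^v$ to a proper immersion $\ze^v$. The $\ze_j$ are the connected components of the $\ze^v$.
\item Let $w$ be a child of $v$, $L\ge L_0$, and $\rho=|\Ph_k-x_k^w|$. For large $k$, the neck region $\Omega_k^w(L)=\{Lr_k^w\le\rho\le r_k^v/L\}\subset\Sigma$ is a finite union of annuli on which
\begin{equation}\label{decay}
\rho\,|\II_k|+\frac{|(\Ph_k-x_k^w)^\perp|}{\rho}\le\Big(\frac{L_0\rho}{r_k^v}\Big)^\delta+\Big(\frac{L_0r_k^w}{\rho}\Big)^\delta.
\end{equation}
The Dirichlet energy of $\Omega_k^w(L)$ is at most $CL^{-2\delta}$, and on each annulus the oscillation of the Gauss map is at most $CL^{-\delta}$.
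\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
Every sequence of closed Willmore surfaces in $\R^n$ with fixed genus and bounded energy has a subsequence which satisfies \eqref{identity} with Willmore immersions $\ze_j$.
\end{cor}

Thus the conditions on the conformal class in \cite{BR}, on the residue in \cite{LR} and on the index in \cite{Ma} are not needed for the energy identity. The lower bound in \eqref{hyp}, in contrast, cannot be dropped.

\begin{thm}[Loss of energy under compression]\label{thm:ex}
For every $\eta>0$ there are constrained Willmore embeddings $\Ph_k:\mathbb S^2\to\R^3$ with $\gamma_k=0$ and $\beta_k=-2\alpha_k\to+\infty$ which converge in $C^1$ to the unit sphere and satisfy
\[
4\pi<\lim_{k\to\infty}\W(\Ph_k)<4\pi+\eta.
\]
\end{thm}

Because of the $C^1$-convergence, all blow-ups of this sequence are planes, so the energy identity fails. The example mentioned in the introduction of \cite{SW} converges in $W^{2,2}$ and loses no energy. We do not know whether quantization persists in the regime $\A=1$, $\alpha_k\ge0$, $\gamma_k^2/(1+\alpha_k)\to\infty$, which neither theorem covers.

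The proof of Theorem \ref{thm:main} rests on a sign. A neck is close to a biharmonic graph, and the only mode whose energy does not decay is $t\log t\cos\theta$ in polar coordinates, up to rotation. The rotational residue is linear in its amplitude, so the contributions of different necks can cancel. The flux associated with dilations is quadratic in the amplitude and \emph{positive}. We therefore decompose the surface by spheres in $\R^n$ instead of circles in the domain. The fluxes of all necks crossing one sphere add up to a negligible error, and hence each of them is negligible. The conservation law for dilations is due to Rivi\`ere \cite{Ri}, see also Bernard \cite{Be}. The role of the logarithmic mode is known from \cite{LYZ}, and an extrinsic comparison with biharmonic graphs is used by Li and Yin \cite{LY2} when the residues vanish. Our use of the flux is analogous to that of the Pohozaev identity for harmonic maps \cite{SU}.

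Section \ref{sec:not} fixes notation. Section \ref{sec:eps} contains an $\eps$-regularity result which is uniform in the coefficients, and Section \ref{sec:neck} the estimate in neck regions. Theorems \ref{thm:main} and \ref{thm:cont} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:ex} in Section \ref{sec:ex}. The bubble-neck decomposition is carried out in Appendix \ref{app:bubble}, and the conservation law is derived in Appendix \ref{app:law}.

\section{Notation and definitions}\label{sec:not}

Balls in $\R^n$ are denoted by $B_r(x)$ and disks in $\R^2$ by $D_r$. The superscripts $\top$ and $\perp$ denote tangential and normal parts, and $\nabla^\perp$, $\Delta^\perp$ are the connection and the Laplacian of the normal bundle. We sum over repeated indices.

\subsection{Constrained Willmore surfaces}
In an orthonormal frame, the equation reads in every codimension
\begin{equation}\label{EL}
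\vW:=\Delta^\perp\vH+\langle\II_{ij},\vH\rangle\II_{ij}-2|\vH|^2\vH=2\alpha\vH+(\beta+\gamma K)\vec n,
\end{equation}
where the last term is absent for $n>3$. The immersion $(\Ph-x)/\rho$ has the coefficients
\begin{equation}\label{scal}
\tilde\alpha=\rho^2\alpha,\qquad\tilde\beta=\rho^3\beta,\qquad\tilde\gamma=\rho\gamma.
\end{equation}
Let $\CC$ be the class of constrained Willmore immersions $\Ph:\Sigma\to\R^n$ with $\A(\Ph)=1$, $\W(\Ph)\le\Lambda$ and
\begin{equation}\label{T}
\alpha\ge\gamma^2/\Lambda-\Lambda.
\end{equation}
Condition \eqref{T} is preserved by \eqref{scal} if $\rho\le1$. To $\Ph\in\CC$ we associate the length
\[
\ell=(1+|\alpha|)^{-1/2}.
\]
Unless indicated otherwise, constants $c,C>0$ depend only on $n$, $p$ and $\Lambda$. Note that $\E\le C$ on $\CC$.

\subsection{Monotonicity and compactness}
By Simon's monotonicity formula and diameter estimate \cite[Section 1]{Si}, all $\Ph\in\CC$, $x\in\R^n$ and $\rho>0$ satisfy
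\begin{equation}\label{simon}
\mu\big(\Ph^{-1}(B_\rho(x))\big)\le C\rho^2,\qquad\int_\Sigma\frac{|(\Ph-x)^\perp|^2}{|\Ph-x|^4}\dd\mu\le C,\qquad\diam\Ph(\Sigma)\le C.
\end{equation}

We also use Breuning's local version \cite{Br} of Langer's compactness theorem \cite{La}. Let $O\subset\R^n$ be open and let $f_k:M_k\to O$ be proper immersions of surfaces without boundary. Suppose that over each compact subset of $O$ the area and each $|\nabla^l\II_k|$, $l\ge0$, are bounded uniformly in $k$. Then a subsequence \emph{converges smoothly in $O$} to a proper immersion $f:M\to O$, where $M$ may be disconnected. This means that there are open sets $U_k$ exhausting $M$ and embeddings $\phi_k:U_k\to M_k$ such that $f_k\circ\phi_k\to f$ in $C^\infty_{\rm loc}(M)$, and that for each compact $F\subset O$ there is a compact $F'\subset M$ with $f_k^{-1}(F)\subset\phi_k(F')$ for large $k$.

\section{\texorpdfstring{$\eps$}{epsilon}-regularity for constrained Willmore surfaces}\label{sec:eps}

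For Willmore surfaces, $\eps$-regularity goes back to \cite{KS,Ri}. The constants in the constrained version \cite[Theorem 1.1]{SW} depend on the coefficients. We need estimates which depend only on \eqref{T}.

\begin{lemma}\label{lem:graph}
Let $u:D_1\to\R^{n-2}$ be smooth with $|Du|+|D^2u|\le\eps\le1$. Suppose that its graph solves \eqref{EL} with coefficients satisfying \eqref{T}. Then
\[
|\beta|\le C(1+|\alpha|)\eps\qquad\text{and}\qquad\|D^lu\|_{L^\infty(D_{1/2})}\le C_l\eps\quad\text{for all }l\ge1.
\]
\end{lemma}

\begin{proof}
Set $\lambda=(2\alpha+2\Lambda+1)^{1/2}\ge1$. By \eqref{T}, $\lambda^2$ is comparable to $1+|\alpha|$, and $|\gamma|\le C\lambda$. For $n=3$, we test \eqref{EL3} with a fixed cutoff function and move the Laplacian onto it. This gives $|\beta|\le C\lambda^2\eps$.

Let $v=H+\beta/\lambda^2$ if $n=3$, and $v=\vH$ if $n>3$. Then $|v|\le C\eps$. For $n=3$,
\[
\Delta_gv-\lambda^2v=\gamma K-2H(H^2-K)-(2\Lambda+1)H.
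\]
For $n>3$ we use that, by the Codazzi equation, $\Delta_g\vH-\Delta^\perp\vH$ consists of terms bilinear in $(\II,D\vH)$ and terms cubic in $\II$. In both cases,
\begin{equation}\label{veq}
\mathcal Lv-\lambda^2v=\lambda f,\qquad\mathcal L=g^{ij}\partial_{ij}+b^i\partial_i.
\end{equation}
Here $g^{ij}$ is a smooth function of $Du$. The matrices $b^i$ and the term $f$ are smooth functions of $(Du,D^2u)$ with bounds independent of $\alpha,\beta,\gamma$, and $f$ vanishes when $D^2u=0$. Writing $\vH=(\vH',\vH'')\in\R^2\times\R^{n-2}$, we also have
\begin{equation}\label{ueq}
g^{ij}\partial_{ij}u=2\vH''-2Du\,\vH'.
\end{equation}

If $\mathcal Lw-\lambda^2w=F$, then $w(x)\cos\lambda t$ solves an elliptic equation with operator $\mathcal L+\partial_t^2$ and right-hand side $F\cos\lambda t$. This is Agmon's device \cite{Ag}. The principal part is scalar with Lipschitz coefficients, and the $b^i$ are bounded. So the interior $W^{2,q}$-estimate \cite[Theorem 9.11]{GT} gives, for $s'<s$ and $1<q<\infty$,
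\begin{equation}\label{agmon}
\lambda\|Dw\|_{L^q(D_{s'})}+\|D^2w\|_{L^q(D_{s'})}\le C_{q,s,s'}\big(\|F\|_{L^q(D_s)}+\|w\|_{L^q(D_s)}\big).
\end{equation}
We claim that for all $l\ge1$, $q<\infty$ and $s<1$,
\begin{equation}\label{ind}
\|v\|_{W^{l,q}(D_s)}+\lambda^{-1}\|v\|_{W^{l+1,q}(D_s)}+\|Du\|_{W^{l+1,q}(D_s)}\le C_{l,q,s}\,\eps.
\end{equation}
For $l=1$, apply \eqref{agmon} to \eqref{veq}, and then the $W^{2,q}$-estimate to the derivative of \eqref{ueq}. Assume \eqref{ind} for some $l$, and differentiate \eqref{veq} $l$ times. The expression $(\mathcal L-\lambda^2)D^lv$ consists of $\lambda D^lf$ and of terms linear in $Dv,\dots,D^{l+1}v$ whose coefficients involve $Du,\dots,D^{l+2}u$. By H\"older's inequality it is $O(\lambda\eps)$ in every $L^q(D_s)$. Now \eqref{agmon} gives the bounds on $v$ for $l+1$. Differentiating \eqref{ueq} $l+1$ times gives the bound on $u$. This proves \eqref{ind}, and Sobolev's embedding finishes the proof.
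\end{proof}

Suppose that $\Ph\in\CC$, $\rho\le1$, and $\rho|\II|\le\eps\le1$ on the geodesic ball of radius $\rho$ about $\xi\in\Sigma$. Then a neighborhood of $\xi$ in this ball is a graph over the disk of radius $c\rho$ in the tangent plane, with $|Du|+c\rho|D^2u|\le\eps$. So the ball has area at least $c\rho^2$, and Lemma \ref{lem:graph} gives after rescaling
\begin{equation}\label{cov}
\rho^{l+1}|\nabla^l\II|(\xi)\le C_l\eps,\qquad\rho^3|\beta|\le C(1+\rho^2|\alpha|).
\end{equation}

\begin{prop}\label{prop:eps}
There is $\eps_0>0$ with the following property. If $\Ph\in\CC$, $r\le1$ and $\eps:=\int_{\Ph^{-1}(B_r(x))}|\II|^2\dd\mu\le\eps_0$, then $r^{l+1}|\nabla^l\II|\le C_l\sqrt\eps$ on $\Ph^{-1}(B_{r/2}(x))$ for all $l\ge0$.
\end{prop}

\begin{proof}
We use the point selection of Choi and Schoen \cite{CS}. Let $\Theta$ be the maximum of $(r-|\Ph-x|)_+|\II|$, attained at $\xi$. We may assume $\Theta>0$. Put
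\[
d=r-|\Ph(\xi)-x|,\qquad\rho=\frac{d}{2\max\{2\Theta,1\}},\qquad\tau=2\rho|\II(\xi)|=\min\{\Theta,1/2\}.
\]
On the geodesic ball of radius $\rho$ about $\xi$ we have $\rho|\II|\le\tau$. By \eqref{cov}, $\rho^2|\nabla\II|\le C\tau$ on the ball of half the radius. Hence $\rho|\II|\ge\tau/4$ on a ball of radius $c\rho$, and $\eps\ge c\tau^2$. For small $\eps_0$ this forces $\Theta\le C\sqrt\eps$. The bounds on the derivatives follow from \eqref{cov}.
\end{proof}

\begin{lemma}\label{lem:coef}
For $\Ph\in\CC$, the rescaled coefficients \eqref{scal} satisfy
\begin{equation}\label{coef}
|\tilde\alpha|\le(\rho/\ell)^2,\qquad|\tilde\beta|\le C\rho\,(\rho/\ell)^2,\qquad|\tilde\gamma|\le C\rho/\ell.
\end{equation}
\end{lemma}

\begin{proof}
Only $|\beta|\le C(1+|\alpha|)$ needs proof. Take a maximal disjoint family of balls of radius $r$, each carrying Dirichlet energy greater than $\eps_0$. It has at most $C$ members, so by \eqref{simon} the doubled balls contain area at most $Cr^2$. Fix $r\le1$ with $Cr^2<1$. Since $\A(\Ph)=1$, some point $\Ph(\xi)$ lies outside the doubled balls, and then $B_r(\Ph(\xi))$ carries energy at most $\eps_0$. Proposition \ref{prop:eps} and \eqref{cov} give the claim.
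\end{proof}

\section{Decay estimates in neck regions}\label{sec:neck}

We measure the distance of a surface from being a plane through the origin by the scale invariant function
\[
\omega=|\Ph|\,|\II|+\frac{|\Ph^\perp|}{|\Ph|}.
\]
Our aim is to show that if $\omega$ is small in a spherical shell, then it decays towards the middle of the shell. The strategy is as follows.
\begin{enumerate}[label=\arabic*)]
\item If the decay fails, then after normalization each sheet converges to a biharmonic function on a cover of the punctured plane.
\item The growth of these functions allows only linear and logarithmic modes.
\item The conservation law for dilations, summed over all sheets, excludes the logarithmic modes.
\end{enumerate}

\subsection{The conservation law for dilations}
Every immersion satisfies
\begin{equation}\label{law}
\Div_gJ=\langle\vW,\Ph^\perp\rangle,\qquad J(X):=\langle\nabla_X^\perp\vH,\Ph^\perp\rangle-\langle\vH,\nabla_X^\perp\Ph^\perp\rangle-|\vH|^2\langle\Ph,d\Ph(X)\rangle.
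\end{equation}
A derivation is given in Appendix \ref{app:law}. What matters is that $J$ is quadratic in the quantities controlled by $\omega$.

\subsection{The linear problem}
Let $Z_m=(0,\infty)\times\R/2\pi m\mathbb Z$, with coordinates $(t,\theta)$ and metric $dt^2+t^2d\theta^2$, be the $m$-fold cover of the punctured plane.

\begin{lemma}\label{lem:lin}
Let $0<\delta<1/m$ and let $u:Z_m\to\R^{n-2}$ be biharmonic with
\begin{equation}\label{growth}
t|D^2u|+t^{-1}|u-t\partial_tu|\le\max\{t^\delta,t^{-\delta}\}.
\end{equation}
Then $u=t\log t\;e(\theta)+t\,\hat e(\theta)$, where $e$ and $\hat e$ are combinations of $\cos\theta$ and $\sin\theta$ with coefficients in $\R^{n-2}$. In particular,
\begin{equation}\label{modes}
\tfrac12\Delta u=t^{-1}e(\theta),\qquad u-t\partial_tu=-t\,e(\theta).
\end{equation}
\end{lemma}

\begin{proof}
The Fourier coefficient of $\exp(ij\theta/m)$ of a harmonic function on $Z_m$ is a combination of $t^{j/m}$ and $t^{-j/m}$, or of $1$ and $\log t$ if $j=0$. If the function is bounded by $Ct^\kappa\max\{t^\delta,t^{-\delta}\}$ with $\kappa\in\{1,-1\}$, then only the power $t^\kappa$ can occur, since $\delta<1/m$.

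With $\kappa=-1$ this gives $\Delta u=2t^{-1}e(\theta)$. Hence $u_1=u-t\log t\,e(\theta)$ is harmonic, and so is $u_1-t\partial_tu_1$. The latter satisfies the bound with $\kappa=1$. The operator $1-t\partial_t$ multiplies $t^\nu$ by $1-\nu$ and is injective on the span of $1$ and $\log t$. So only the power $t$ occurs in $u_1$.
\end{proof}

\subsection{The neck estimate}
Suppose that $\Ph\in\CC$ and $\omega\le1/2$ on $\{r\le|\Ph|\le R\}$. Then $|\nabla|\Ph||\ge1/2$ there. So this set is a finite union of annuli, each swept out by gradient lines of $|\Ph|$ running from one boundary sphere to the other. Integrating $\Div_g\Ph^\top=2+2\langle\vH,\Ph\rangle$ over $\{|\Ph|<\rho\}$ and using \eqref{simon}, we find an integer $N=N(n,p,\Lambda)\ge1$ such that
\begin{equation}\label{length}
\operatorname{length}\{|\Ph|=\rho\}\le2\pi N\rho\qquad\text{for }r\le\rho\le R.
\end{equation}
We fix $\delta=1/(N+2)$, so that $\delta<1/N$ and $\delta<1/2$.

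\begin{prop}\label{prop:neck}
There is $\eps_1\in(0,1/2)$ with the following property. Let $\Ph\in\CC$ and $0<r<R\le1$ with $\ell\notin(r,R)$. If $\omega\le\eps_1$ on $\{r\le|\Ph|\le R\}$, then on this set
\[
\omega\le\big(|\Ph|/R\big)^\delta+\big(r/|\Ph|\big)^\delta.
\]
\end{prop}

\begin{proof}
Suppose not. Then there are counterexamples $\Ph_k,r_k,R_k$ with $\omega_k\le1/k$. We pass to subsequences freely.

\medskip\noindent\textbf{Part 1. Normalization.}
Let $w_k(\rho)=(\rho/R_k)^\delta+(r_k/\rho)^\delta$. The maximum of $\omega_k/w_k(|\Ph_k|)$ on $\{r_k\le|\Ph_k|\le R_k\}$ is greater than $1$. Let it be attained at $\xi_k$, and set
\[
\rho_k=|\Ph_k(\xi_k)|,\qquad\tau_k=\omega_k(\xi_k),\qquad\Ps_k=\Ph_k/\rho_k.
\]
We have $w_k(\rho_k)<\tau_k\to0$. Since $\delta<1/2$, it follows that
\begin{equation}\label{small}
r_k/\rho_k\to0,\qquad\rho_k\le\rho_k/R_k=o(\tau_k^2).
\end{equation}
Moreover $w_k(t\rho_k)\le\max\{t^\delta,t^{-\delta}\}w_k(\rho_k)$. So for each $T>1$ and large $k$, maximality gives
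\begin{equation}\label{omk}
\omega_k\le\tau_k\max\{|\Ps_k|^\delta,|\Ps_k|^{-\delta}\}\qquad\text{on }\{1/T\le|\Ps_k|\le T\}.
\end{equation}
From now on, geometric quantities refer to $\Ps_k$, whose coefficients are $\tilde\alpha_k,\tilde\beta_k,\tilde\gamma_k$.

\medskip\noindent\textbf{Part 2. The sheets.}
Let $\Gamma$ be a component of $\Gamma_k=\{|\Ps_k|=1\}$, let $P\subset\R^n$ be the linear tangent plane at one of its points, and let $\pi_P$ be the orthogonal projection. For $T>4$, let $U$ be the component of $\{1/T\le|\Ps_k|\le T\}$ containing $\Gamma$. By \eqref{length} and the gradient lines, $U$ has intrinsic diameter at most $C_T$. By \eqref{omk}, all tangent planes of $U$ are $C_T\tau_k$-close to $P$. Since $|\Ps_k^\perp|\le C_T\tau_k$, the image $\Ps_k(U)$ is $C_T\tau_k$-close to $P$ as well.

Thus, for large $k$, $\pi_P\circ\Ps_k$ is a local diffeomorphism on $U$. Its modulus increases along the gradient lines, and it maps $\partial U$ outside the annulus $\{2/T\le|y|\le T/2\}\subset P$. It is therefore a connected covering over this annulus. The degree $m\ge1$ is the winding number of $\pi_P\circ\Ps_k(\Gamma)$, and $\Gamma$ has length $2\pi m(1+o(1))$. By \eqref{length}, the degrees of all components add up to at most $N$. We may assume that the number of components and their degrees $m_i$ do not depend on $k$.

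After a rotation depending on $i$ and $k$, the $i$-th sheet is the graph of a function $u_{k,i}$ with values in $\R^{n-2}$. The domains exhaust $Z_{m_i}$, and $|u_{k,i}|+|Du_{k,i}|+|D^2u_{k,i}|=O(\tau_k)$ on compact sets. Lemma \ref{lem:graph} applies on small disks and gives $u_{k,i}/\tau_k\to u_i$ in $C^\infty_{\rm loc}(Z_{m_i})$. The position vector differs from $(0,u_{k,i}-t\partial_tu_{k,i})$ by a tangent vector. Identifying $\R^{n-2}$ with $P^\perp$, we obtain in $C^\infty_{\rm loc}$
\begin{equation}\label{lim}
\frac{\II_k}{\tau_k}\to D^2u_i,\qquad\frac{\vH_k}{\tau_k}\to\frac12\Delta u_i,\qquad\frac{\vW_k}{\tau_k}\to\frac12\Delta^2u_i,\qquad\frac{\Ps_k^\perp}{\tau_k}\to u_i-t\partial_tu_i.
\end{equation}
By \eqref{omk}, each $u_i$ satisfies \eqref{growth}. Since $\omega_k(\xi_k)=\tau_k$ and $\xi_k\in\Gamma_k$, the left-hand side of \eqref{growth} equals $1$ at some point, for some $i$. We will reach a contradiction by showing that every $u_i$ is of the form $t\,\hat e(\theta)$, for which this left-hand side vanishes.

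\medskip\noindent\textbf{Part 3. The case $R_k\le\ell_k$.}
By \eqref{coef} and \eqref{small},
\begin{equation}\label{tiny}
|\tilde\alpha_k|+|\tilde\beta_k|+|\tilde\gamma_k|\le C\rho_k/R_k=o(\tau_k^2).
\end{equation}
Dividing \eqref{EL} by $\tau_k$ shows $\Delta^2u_i=0$. So Lemma \ref{lem:lin} applies to $u_i$ and yields a function $e_i$.

The set $\{|\Ps_k|\le1\}$ is a compact surface with boundary $\Gamma_k$. Let $\nu$ be its outer conormal. By \eqref{law}, \eqref{EL}, \eqref{simon} and \eqref{tiny},
\begin{equation}\label{flux}
\Big|\int_{\Gamma_k}J(\nu)\dd s\Big|\le\int_{\{|\Ps_k|<1\}}\big(2|\tilde\alpha_k||\vH_k|+|\tilde\beta_k|+|\tilde\gamma_k||K_k|\big)\dd\mu=o(\tau_k^2).
\end{equation}
On every sheet, $\Gamma_k$ converges to $\{t=1\}$ and $\nu$ converges to $\partial_t$. By \eqref{lim} and \eqref{modes}, on the $i$-th component
\[
\frac{J(\nu)}{\tau_k^2}\to\Big[\big\langle\partial_t(t^{-1}e_i),-te_i\big\rangle-\big\langle t^{-1}e_i,\partial_t(-te_i)\big\rangle-t\,|t^{-1}e_i|^2\Big]_{t=1}=|e_i|^2+|e_i|^2-|e_i|^2.
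\]
The function $J(\nu)$ is not affected by the rotations in Part 2. So \eqref{flux} gives
\[
\sum_i\int_0^{2\pi m_i}|e_i(\theta)|^2\dd\theta=0.
\]
Hence all $e_i$ vanish, which is the desired contradiction.

\medskip\noindent\textbf{Part 4. The case $\ell_k\le r_k$.}
Now $\rho_k/\ell_k\to\infty$. Since $\rho_k\le1$ and $\alpha_k\ge-\Lambda$, this means $\tilde\alpha_k\to+\infty$. By \eqref{coef} and \eqref{small}, $\tilde\gamma_k/\tilde\alpha_k\to0$ and $|\tilde\beta_k|/\tilde\alpha_k\le C\rho_k=o(\tau_k)$. Dividing \eqref{EL} by $\tilde\alpha_k\tau_k$ shows $\Delta u_i=0$. By Lemma \ref{lem:lin} and \eqref{modes}, all $e_i$ vanish again.
\end{proof}

\begin{remark}
In \eqref{flux} it is essential that the surface has no boundary or singularity inside the ball. The examples of \cite{LYZ}, on which $|\Ph||\II|$ is small but does not decay, show that there is no such estimate for a single annulus.
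\end{remark}

\section{Proof of main results}\label{sec:proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:cont} and Corollary \ref{cor}]
After a dilation and a translation, $\Ph_k\in\CC$ and $0\in\Ph_k(\Sigma)$. Proposition \ref{prop:bubble} provides the tree, the constant $L_0$ and statement 1) of Theorem \ref{thm:cont}. We enlarge $L_0$ so that $\Ph_k(\Sigma)\subset B_{L_0}(0)$ and, for each $v$, the balls $B_{2/L_0}(a)$, $a\in S^v$, are disjoint and contained in $B_{L_0}(0)$.

\medskip\noindent\textbf{Part 1. The bubbles.}
By Propositions \ref{prop:bubble} b) and \ref{prop:eps} and by \eqref{simon}, the compactness theorem applies to $(\Ph_k-x_k^v)/r_k^v$ in $\R^n\setminus S^v$. We obtain a proper limit $\ze^v:M^v\to\R^n\setminus S^v$, which inherits an orientation along a subsequence.

If $r_k^v/\ell_k$ is bounded, the rescaled coefficients subconverge by \eqref{coef}, and $\ze^v$ solves \eqref{EL} with the limiting coefficients. In particular, limits of Willmore surfaces are Willmore. Otherwise we may assume $\tilde\alpha_k\to+\infty$. Then $\tilde\gamma_k/\tilde\alpha_k\to0$, and $\tilde\beta_k/\tilde\alpha_k$ is bounded. Dividing \eqref{EL} by $\tilde\alpha_k$, we see that $\ze^v$ is minimal if $n>3$ and has constant mean curvature $H_0$ if $n=3$. In the latter case it solves \eqref{EL3} with $(\alpha,\beta,\gamma)=(H_0^2,0,-2H_0)$. So $\ze^v$ is always constrained Willmore.

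\medskip\noindent\textbf{Part 2. The necks.}
Let $w$ be a child of $v$. By Proposition \ref{prop:bubble} c), we may apply Proposition \ref{prop:neck} to $\Ph_k-x_k^w$ with $r=L_0r_k^w$ and $R=r_k^v/L_0$. This is \eqref{decay}. By \eqref{simon}, the energy in a dyadic shell is at most $C\sup\omega^2$. Summing over the shells gives
\begin{equation}\label{noneck}
\int_{\Omega_k^w(L)}|\II_k|^2\dd\mu\le CL^{-2\delta},
\end{equation}
where $C$ now also depends on $L_0$. Any two points in a component of $\Omega_k^w(L)$ are joined by two gradient lines of $\rho$ and an arc of a level curve. By \eqref{decay} and \eqref{length}, the integral of $|\II_k|$ along this path is at most $CL^{-\delta}$. This bounds the oscillation of the Gauss map and proves statement 3).

\medskip\noindent\textbf{Part 3. The energy identity.}
For $L>L_0$ define the bubble regions
\[
\mathcal B_k^v(L)=\{|\Ph_k-x_k^v|<Lr_k^v\}\setminus\bigcup_{w\text{ child of }v}\{|\Ph_k-x_k^w|\le r_k^v/L\}.
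\]
For large $k$, the bubble regions and the neck regions form a partition of $\Sigma$. The corresponding part of the limit is $M^v(L)=\{|\ze^v|<L,\ \operatorname{dist}(\ze^v,S^v)>1/L\}$. Its closure is compact, and $\ze^v$ meets the bounding spheres transversally because $\omega\le\eps_1$ near them. By smooth convergence, $\mathcal B_k^v(L)$ is diffeomorphic to $M^v(L)$ for large $k$, and its energies $\W$ and $\E$ converge to those of $M^v(L)$. We let $k\to\infty$ and then $L\to\infty$. Since $|\vH|^2\le|\II|^2$, \eqref{noneck} gives
\[
\lim_{k\to\infty}\W(\Ph_k)=\sum_v\W(\ze^v),\qquad\lim_{k\to\infty}\E(\Ph_k)=\sum_v\E(\ze^v).
\]

\medskip\noindent\textbf{Part 4. The punctures.}
Passing to the limit in \eqref{decay}, we find
\[
\omega\le(L_0|\ze^v-a|)^\delta\quad\text{on }\{0<|\ze^v-a|<1/L_0\},\qquad\omega\le(L_0/|\ze^v|)^\delta\quad\text{on }\{|\ze^v|>L_0\}.
\]
In the first estimate, $a\in S^v$ and $\omega$ is centered at $a$. The bounds $\omega\le\eps_1$ and \eqref{length} persist as well. Hence $M^v\setminus M^v(L)$ consists of finitely many half-open annuli. As in Part 2, the Gauss map converges on each of them to a plane $P$. Since $\omega\to0$, the projection to $P$ is eventually a proper local diffeomorphism, and so a finite covering of a punctured disk or of the exterior of a disk. Thus the annulus is a branch point or an end. It is bi-Lipschitz equivalent to one end of some $Z_m$, hence has infinite modulus and is conformally a punctured disk. So the $M^v$ together have finitely many components, each of the form $\Sigma_j\setminus P_j$.

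Finally, let $q$ be the number of neck annuli and $p_j$ the genus of $\Sigma_j$. Each annulus accounts for two punctures, so $2-2p=\sum_j(2-2p_j)-2q$. Since $\Sigma$ is connected, $q\ge Q-1$. Therefore $\sum_jp_j=p-(q-Q+1)\le p$.
\end{proof}

\begin{remark}
By \eqref{simon}, the Dirichlet integral of $\log|\Ph_k-x_k^w|$ over a neck annulus is at most $C\log(r_k^v/r_k^w)$, so the moduli of these annuli diverge. If the conformal classes stay in a compact set, each neck annulus therefore bounds a disk. Then one $\Sigma_j$ has genus $p$ and the others are spheres, as in \cite{SW}. If the $\alpha_k$ are bounded after normalization, then by \eqref{coef} the limits at all vertices other than the root are unconstrained Willmore surfaces.
\end{remark}

\section{Loss of energy for unbounded Lagrange multipliers}\label{sec:ex}

Solutions bifurcating from the round sphere along spherical harmonics are well known, see \cite{NT}. We follow the scheme of Crandall and Rabinowitz \cite{CR}. The point is to show that the branch of degree $l$ reaches an energy level above $4\pi$ which does not depend on $l$. In this section all constants are absolute, and $\nabla$, $\Delta$ refer to the round metric $g_0$.

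Let $Y_j$ be the $L^2$-normalized zonal harmonic of degree $j$, with eigenvalue $\lambda_j=j(j+1)$. For even $l\ge2$, let $X_l$ be the space of functions $u=\sum_{j\text{ even}}u_jY_j$ with finite norm
\[
\|u\|_l^2=\sum_jm_j^2|u_j|^2,\qquad m_j=(1+\lambda_j)\Big(1+\frac{|\lambda_j-\lambda_l|}{l}\Big).
\]
These are the axisymmetric, even functions in $W^{4,2}(\mathbb S^2)$.

\begin{lemma}\label{lem:norm}
If $\|u\|_l\le1$, then $\|u\|_{W^{i,2}}\le Cl^{i-2}$ for $i=1,\dots,4$, and
\[
\|u\|_{L^\infty}\le Cl^{-1},\qquad\|\nabla u\|_{L^\infty}\le Cl^{-1/2},\qquad\|\nabla^2u\|_{L^\infty}\le Cl^{1/2}.
\]
\end{lemma}

\begin{proof}
We have $|\lambda_j-\lambda_l|=|j-l|(j+l+1)$. So $m_j\ge c(1+j)^2(1+|j-l|)$ for all $j$, and $m_j\ge cj^4/l$ for $j\ge2l$. This gives $(1+j)^i\le Cl^{i-2}m_j$ for $1\le i\le4$, which is the first claim. The bound $|Y_j|\le C(1+j)^{1/2}$ and Bernstein's inequality on great circles give $|\nabla^iY_j|\le C(1+j)^{i+1/2}$ for $i\le2$. Hence
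\[
\|\nabla^iu\|_{L^\infty}^2\le C\sum_j(1+j)^{2i+1}m_j^{-2}.
\]
Splitting the sum at $j=l/2$ and $j=2l$, we see that it is $O(l^{-2})$, $O(l^{-1})$, $O(l)$ for $i=0,1,2$ respectively.
\end{proof}

The radial graph $x\mapsto(1+u(x))x$, with the inner normal, has the fundamental forms
\begin{equation}\label{forms}
g=(1+u)^2g_0+du\otimes du,\qquad\langle\II,\vec n\rangle=\frac{(1+u)^2g_0+2\,du\otimes du-(1+u)\nabla^2u}{\sqrt{(1+u)^2+g_0(\nabla u,\nabla u)}}.
\end{equation}
Define $Q_1$ and $Q_2$ by
\[
2(H-1)=-(\Delta+2)u+Q_1(u),\qquad2\Delta_gH+4H(H^2-K)=-\Delta(\Delta+2)u+Q_2(u).
\]
Both vanish to second order at $u=0$ and preserve the symmetries. Equation \eqref{EL3} with $\gamma=0$ and $\beta=-2\alpha=\lambda$ becomes
\begin{equation}\label{bif}
(\Delta+\lambda)(\Delta+2)u=Q_2(u)+\lambda Q_1(u).
\end{equation}

\begin{lemma}\label{lem:Q}
For large $l$ and $\|u\|_l\le1/2$, the maps $F=l^{-1}Q_2$ and $F=lQ_1$ satisfy
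\[
\|F(u)\|_{L^2}\le C\|u\|_l^2,\qquad\|DF(u)\|_{X_l\to L^2}\le C\|u\|_l.
\]
\end{lemma}

\begin{proof}
By \eqref{forms}, $H$ is affine in $\nabla^2u$. Its coefficients, like $g$, are analytic functions of $(u,\nabla u)$ near $0$ and are even in $\nabla u$. So they differ from their values at $0$ by $O(|u|+|\nabla u|^2)$, and their derivatives with respect to the variable $\nabla u$ are $O(|\nabla u|)$. The Christoffel symbols of $g$ and $g_0$ differ by $O(|\nabla u|(1+|\nabla^2u|))$. Hence, for small $(u,\nabla u)$,
\begin{align*}
|Q_1(u)|&\le C(|u|+|\nabla u|^2)(1+|\nabla^2u|),\\
|Q_2(u)|&\le C\big[(|u|+|\nabla u|^2)|\nabla^4u|+|\nabla u|(1+|\nabla^2u|)|\nabla^3u|+1+|\nabla^2u|^3\big].
\end{align*}
The same holds for complex-valued $u$. By Lemma \ref{lem:norm}, for large $l$ and $\|u\|_l\le1$,
\[
\|Q_1(u)\|_{L^2}\le Cl^{-1},\qquad\|Q_2(u)\|_{L^2}\le C\big[l^{-1}l^2+l^{-1/2}l^{1/2}l+1+l\big]\le Cl.
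\]
Thus $F$ is holomorphic and bounded by $C$ on the unit ball of the complexification of $X_l$. Since $F(0)=0$ and $DF(0)=0$, Cauchy's estimates give the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
Let $e=Y_l/m_l$ and $0<\eps\le1/4$. We look for a solution of \eqref{bif} of the form
\[
u=\eps(e+w),\qquad\lambda=\lambda_l+ls,\qquad w\in X_l,\quad w\perp Y_l,\quad s\in\R.
\]
After division by $l\eps$, the equation reads
\begin{equation}\label{fix}
l^{-1}(\Delta+\lambda_l)(\Delta+2)w+s(\Delta+2)e=-s(\Delta+2)w+(l\eps)^{-1}(Q_2+\lambda Q_1)(\eps(e+w)).
\end{equation}
For even $j\ne l$ we have $|\lambda_j-2|\ge c(1+\lambda_j)$ and $|\lambda_j-\lambda_l|\ge l$, so $l^{-1}|\lambda_j-\lambda_l||\lambda_j-2|\ge cm_j$. Also $(\Delta+2)e=-\frac{\lambda_l-2}{\lambda_l+1}Y_l$. So the left-hand side of \eqref{fix} is an isomorphism from the pairs $(w,s)$ onto the axisymmetric, even $L^2$-functions, and its inverse is bounded uniformly in $l$.

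On the ball $\|w\|_l+|s|\le\tau\le1$, Lemma \ref{lem:Q} shows that the right-hand side of \eqref{fix} has norm at most $C(\tau^2+\eps)$ and Lipschitz constant at most $C(\tau+\eps)$. Take $\tau=C_1\eps$ with $C_1$ large. The contraction principle then yields a solution for all small $\eps$ and all large even $l$, where the smallness of $\eps$ does not depend on $l$.

The solution lies in $W^{4,2}\subset C^{2,1/2}$. Schauder theory, applied alternately to \eqref{EL3} and to the equation expressing $H$ in terms of $u$, shows that it is smooth. By Lemma \ref{lem:norm}, $u\to0$ in $C^1$ as $l\to\infty$. So the radial graphs are embedded and converge in $C^1$ to the unit sphere, while $\beta=-2\alpha=\lambda\to\infty$.

It remains to compute the energy. We have $\dd\mu=(1+O(l^{-1}))\dd\mu_{g_0}$, $\|Q_1(u)\|_{L^2}=O(l^{-1})$ and $\int(\Delta+2)u\dd\mu_{g_0}=O(l^{-1})$. Hence
\[
\W=4\pi+\frac{\eps^2}4\Big(\|(\Delta+2)e\|_{L^2}^2+\|(\Delta+2)w\|_{L^2}^2\Big)+O(l^{-1}).
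\]
The first norm tends to $1$, and the second is at most $2C_1\eps$. For fixed small $\eps$, a subsequence of the energies therefore converges to a number in $[4\pi+\eps^2/4,\,4\pi+\eps^2/2]$.
\end{proof}

\appendix
\section{The bubble-neck decomposition}\label{app:bubble}

We adapt the usual bubble tree construction \cite{Pa,BR} to balls in $\R^n$, so that the conformal structure plays no role. A \emph{frame} $v$ is a sequence $(x_k^v,r_k^v)$ of points and radii. We denote by $\nu_k^v$ the image of the measure $|\II_k|^2\mu_k$ under $(\Ph_k-x_k^v)/r_k^v$. These measures have no atoms, and their mass is at most $C$.

\begin{prop}\label{prop:bubble}
Let $\Ph_k\in\CC$. Along a subsequence there are a finite tree of frames with root $(0,1)$ and a constant $L_0$ such that:
\begin{enumerate}[label=\alph*)]
\item Statement 1) of Theorem \ref{thm:cont} holds.
\item Each $x\in\R^n\setminus S^v$ is the center of a ball $B$ with $\nu_k^v(B)\le\eps_0$ for large $k$.
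\item If $w$ is a child of $v$ and $k$ is large, then $\ell_k\notin(L_0r_k^w,r_k^v/L_0)$, and the function $\omega$ of $\Ph_k-x_k^w$ is at most $\eps_1$ on $\Omega_k^w(L_0)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\eta\in(0,\eps_0/2)$ be a small constant, chosen in Step 2.

\medskip\noindent\textbf{Step 1. Concentration of energy.}
Given a frame $v$, starting with the root, we pass to a subsequence with $\nu_k^v\rightharpoonup\nu^v$. Let $S^v$ be the finite set of atoms of $\nu^v$ of mass at least $\eps_0$. Then b) holds for $v$.

Let $a\in S^v$ have mass $\mathfrak m$, and choose $s\in(0,1)$ with $\nu^v(\overline B_{2s}(a))<\mathfrak m+\eta$. Among the closed balls with center in $\overline B_s(a)$ and $\nu_k^v$-mass at least $\mathfrak m-\eta$, let $\overline B_{s_k}(y_k)$ have the least radius. Then $s_k>0$ and $s_k\to0$. Every limit point of $y_k$ is an atom of mass at least $\mathfrak m-\eta>\eta$, so $y_k\to a$. For large $k$,
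\begin{equation}\label{shell}
\nu_k^v\big(B_s(y_k)\setminus\overline B_{s_k}(y_k)\big)<2\eta.
\end{equation}
We declare $w=(x_k^v+r_k^vy_k,\,r_k^vs_k)$ to be a child of $v$, with $a^w=a$.

Every atom of $\nu^w$ has mass at most $\mathfrak m-\eta$. Otherwise, for large $k$, a ball of radius $s_k/2$ with center near $a$ would have $\nu_k^v$-mass greater than $\mathfrak m-\eta$, contradicting minimality. So when we repeat the construction for $w$, the masses drop by at least $\eta$ in each generation. The process therefore stops with a finite tree satisfying a) and b).

\medskip\noindent\textbf{Step 2. Intermediate scales.}
Consider an edge from $v$ to $w$, and write $\Ps_k=\Ph_k-x_k^w$ and $I_k=[2r_k^w,sr_k^v/2]$. Let $\xi\in\Sigma$ with $\rho=|\Ps_k(\xi)|\in I_k$. By \eqref{shell}, Proposition \ref{prop:eps} applies in $B_{\rho/2}(\Ph_k(\xi))$. For small $\eta$, it gives $\rho|\II_k|\le\eps_1/2$ on the geodesic ball of radius $\rho/4$ about $\xi$.

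Call $\rho\in I_k$ \emph{bad} if $|\Ps_k^\perp(\xi)|>\eps_1\rho/2$ for some such $\xi$. Since $|\nabla^\perp\Ps_k^\perp|\le|\II_k||\Ps_k|$, we then have $|\Ps_k^\perp|\ge\eps_1\rho/4$ on a geodesic ball of radius $c\rho$, and so
\[
\int_{\{\rho/2<|\Ps_k|<2\rho\}}\frac{|\Ps_k^\perp|^2}{|\Ps_k|^4}\dd\mu\ge c.
\]
By \eqref{simon}, a maximal family of bad radii with mutual ratios at least $4$ has at most $C$ members. Every bad radius is within a factor $4$ of one of them.

We add $r_k^v$ and $r_k^w$ to this family, and also $\ell_k$ if it lies between them. Along a subsequence, the number of radii is constant and all their ratios converge in $[0,\infty]$. We keep one representative of each class of comparable sequences and obtain
\[
r_k^v=\rho_k^0,\ \rho_k^1,\ \dots,\ \rho_k^{j_0}=r_k^w,\qquad\rho_k^{j+1}/\rho_k^j\to0.
\]
We subdivide the edge by the frames $(x_k^w,\rho_k^j)$, $0<j<j_0$, each with the set $S=\{0\}$. Then a) still holds, and b) holds for the new frames by \eqref{shell}. For large $L_0$ and $k$, the intervals $[L_0\rho_k^{j+1},\rho_k^j/L_0]$ lie in $I_k$ and contain neither $\ell_k$ nor a bad radius. Doing this for every edge proves c).
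\end{proof}

\section{Derivation of the conservation law}\label{app:law}

Let $e_1,e_2$ be an orthonormal frame. Splitting $d\Ph(e_i)$ into the derivatives of $\Ph^\top$ and $\Ph^\perp$ gives
\[
\nabla_{e_i}\Ph^\top=e_i+\langle\II_{ij},\Ph^\perp\rangle e_j,\qquad\nabla^\perp_{e_i}\Ph^\perp=-\II(e_i,\Ph^\top).
\]
With the Codazzi equation, it follows that
\begin{align*}
\Delta^\perp\Ph^\perp&=-2\nabla^\perp_{\Ph^\top}\vH-2\vH-\langle\II_{ij},\Ph^\perp\rangle\II_{ij},\\
\Div_g(|\vH|^2\Ph^\top)&=2\langle\vH,\nabla^\perp_{\Ph^\top}\vH\rangle+2|\vH|^2+2|\vH|^2\langle\vH,\Ph^\perp\rangle.
\end{align*}
Therefore
\begin{align*}
\Div_gJ&=\langle\Delta^\perp\vH,\Ph^\perp\rangle-\langle\vH,\Delta^\perp\Ph^\perp\rangle-\Div_g(|\vH|^2\Ph^\top)\\
&=\big\langle\Delta^\perp\vH+\langle\II_{ij},\vH\rangle\II_{ij}-2|\vH|^2\vH,\ \Ph^\perp\big\rangle,
\end{align*}
which is \eqref{law}.

\begin{thebibliography}{99}
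\bibitem{Ag} S. Agmon, On the eigenfunctions and on the eigenvalues of general elliptic boundary value problems, \emph{Comm. Pure Appl. Math.} 15 (1962).
\bibitem{Be} Y. Bernard, Noether's theorem and the Willmore functional, \emph{Adv. Calc. Var.} 9 (2016).
\bibitem{BR} Y. Bernard and T. Rivi\`ere, Energy quantization for Willmore surfaces and applications, \emph{Ann. of Math.} 180 (2014).
\bibitem{Br} P. Breuning, Immersions with bounded second fundamental form, \emph{J. Geom. Anal.} 25 (2015).
\bibitem{CS} H. I. Choi and R. Schoen, The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature, \emph{Invent. Math.} 81 (1985).
\bibitem{CR} M. G. Crandall and P. H. Rabinowitz, Bifurcation from simple eigenvalues, \emph{J. Funct. Anal.} 8 (1971).
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.
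\bibitem{He} W. Helfrich, Elastic properties of lipid bilayers: theory and possible experiments, \emph{Z. Naturforsch. C} 28 (1973).
\bibitem{KS} E. Kuwert and R. Sch\"atzle, The Willmore flow with small initial energy, \emph{J. Differential Geom.} 57 (2001).
\bibitem{La} J. Langer, A compactness theorem for surfaces with $L_p$-bounded second fundamental form, \emph{Math. Ann.} 270 (1985).
\bibitem{LR} P. Laurain and T. Rivi\`ere, Energy quantization of Willmore surfaces at the boundary of the moduli space, \emph{Duke Math. J.} 167 (2018).
\bibitem{LQ} Y. Li and W. Qi, Three-circle inequalities for almost harmonic functions on cylinders, arXiv:2610.23648.
\bibitem{LY1} Y. Li and H. Yin, 3-circle theorem for Willmore surface I, \emph{J. Lond. Math. Soc.} 111 (2025).
\bibitem{LY2} Y. Li and H. Yin, On the ends of Willmore surfaces with curvature decay, arXiv:2606.01534.
\bibitem{LYZ} Y. Li, H. Yin and J. Zhou, 3-circle theorem for Willmore surfaces II: degeneration of the complex structure, arXiv:2411.06453.
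\bibitem{Ma} D. Martino, Energy quantization for Willmore surfaces with bounded index, arXiv:2305.08668.
\bibitem{NT} T. Nagasawa and I. Takagi, Bifurcating critical points of bending energy under constraints related to the shape of red blood cells, \emph{Calc. Var. Partial Differential Equations} 16 (2003).
\bibitem{Pa} T. H. Parker, Bubble tree convergence for harmonic maps, \emph{J. Differential Geom.} 44 (1996).
\bibitem{Ri} T. Rivi\`ere, Analysis aspects of Willmore surfaces, \emph{Invent. Math.} 174 (2008).
\bibitem{SU} J. Sacks and K. Uhlenbeck, The existence of minimal immersions of 2-spheres, \emph{Ann. of Math.} 113 (1981).
\bibitem{SW} C. Scharrer and A. West, Energy quantization for constrained Willmore surfaces, arXiv:2505.19898.
\bibitem{Si} L. Simon, Existence of surfaces minimizing the Willmore functional, \emph{Comm. Anal. Geom.} 1 (1993).
\end{thebibliography}

\end{document}
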